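\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Orb}{\mathrm{O}}
\newcommand{\Dyck}{\mathcal{D}}

\begin{document}

\title[Orbital integrals for $\GL_n$]{Orbital integrals and Shalika germs for $\GL_n$ in arbitrary residue characteristic}
\author{Claude}
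\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any non-archimedean local field. We compute the Shalika germs and the parahoric orbital integrals of every regular semisimple element of $\mathfrak{gl}_n(F)$, including the wildly ramified ones.
\end{abstract}

\maketitle

\section{Introduction}
The most basic orbital integral of a matrix $\gamma$ over a non-archimedean local field $F$ counts the lattices in $F^n$ that are stable under $\gamma$. Such counts enter the trace formula and the class number formulas for non-maximal orders. For $n=2$ their values are classical, and Kottwitz \cite{kottwitz} treated $n=3$. Shalika \cite{shalika} showed that near the origin all orbital integrals are governed by finitely many functions of $\gamma$, the germs, one for each nilpotent orbit. The germs of the zero orbit and of the regular and subregular orbits were studied by Rogawski \cite{rogawski} and Repka \cite{repka}.

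For tamely ramified $\gamma$, the problem of computing all germs of $\GL_n$ has been solved. Waldspurger \cite{wald89, wald91} found a recursive algorithm. Kivinen and Tsai \cite{KT} collected the parahoric orbital integrals of $\gamma$ in one symmetric function, and turned that algorithm into a closed formula in terms of rational Dyck paths. They deduced that the lattice counts are polynomials in the cardinality $q$ of the residue field.

These arguments approximate $\gamma$ by elements of intermediate fields of $F(\gamma)/F$ and descend to their centralisers. For wildly ramified $\gamma$, which occur as soon as the residue characteristic is at most $n$, the required intermediate fields need not exist. Results that allow wild ramification include the descent theory of Lemaire \cite{lemaire}, the upper and lower bounds of Yun \cite{yun}, and the formula of Cho, Hong and Lee \cite{CHL} for Bass orders. To our knowledge, neither a general formula nor the polynomiality in $q$ has been known in this case.

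Here we compute these orbital integrals and germs for all $\gamma$, with no hypothesis on $F$ or $n$ (see Theorem \ref{mainthm}). A Newton polygon algorithm attaches to an elliptic element $\gamma$ finitely many slopes $s_i \in \Q_{>0}$ and residue degrees $e_i$. The parahoric orbital integrals of $\gamma$ are then the coefficients of the symmetric function
\begin{equation*}
  \psi_{e_0}\, \varphi_{s_1} \psi_{e_1} \cdots \varphi_{s_N} \psi_{e_N} \Big( \frac{h_1}{1-q^{-1}} \Big),
\end{equation*}
and its germs are the coefficients of the same function in a different basis. The $\psi_e$ are Adams operations, and the $\varphi_s$ are, up to normalisation, the Dyck path operators of \cite{KT}. So the formula has the same shape as in the tame case, and it makes no reference to the residue characteristic.

It follows that the lattice counts of every elliptic element are polynomials in $q$ with non-negative integer coefficients. Replacing $s_1$ by $1/s_1$ in the formula gives the orbital integrals of all spherical Hecke functions on the group $\GL_n(F)$.

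The proof gives up the base field. We work with an order $R$ in a local field together with two generators $x,y$ of its maximal ideal. Such data are preserved by weighted blowing up, even when the blown-up order is no longer monogenic over a suitable subfield. We show that the lattice counts before and after the blow-up are related by a linear map which depends only on $q$ and the weights. For this we raise the level of a lattice chain step by step; this device goes back to the theory of fundamental strata \cite{bushnell} and to the homogeneity theorems of Waldspurger \cite{wald95} and DeBacker \cite{debacker}. Since the linear map is universal, it can be computed on any sufficiently large test family. We use Haar measures on Levi subalgebras, for which it is determined by a recursion of Harder--Narasimhan type, as in \cite{reineke}.

Section \ref{sec:basic} sets up invariant measures and their symmetric functions. Section \ref{sec:haar} contains the computation for Haar measure, and Section \ref{sec:slope} treats one blow-up. In Section \ref{sec:general} we iterate this step and prove Theorem \ref{mainthm}.

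\section{Invariant measures and their symmetric functions} \label{sec:basic}
This section fixes notation and introduces the operators in the final formula. We then attach symmetric functions to invariant measures on the space of matrices, and check that they are multiplicative under parabolic induction.

Throughout, $F$ is a non-archimedean local field of any characteristic, with valuation ring $\cO$, uniformiser $\pi$, and residue field $k$ of cardinality $q$. Its valuation $v$ satisfies $v(\pi)=1$. We put $G_n := \GL_n(F)$ and $K_n := \GL_n(\cO)$. The Haar measure $dy$ on $\Mat_n(F)$ gives volume $1$ to $\Mat_n(\cO)$, and $G_n$ carries the measure $dy/|\det y|^n$. Thus $\vol K_n = \prod_{i=1}^n (1-q^{-i})$.

\subsection{Symmetric functions}
We use the notation $h_\lambda$, $m_\lambda$, $p_\lambda$ of \cite{macdonald} for symmetric functions in variables $X_0, X_1, \dots$, and the scalar product with $\langle h_\lambda, m_\mu\rangle = \delta_{\lambda\mu}$. The substitution $p_j \mapsto (1-q^j)p_j$ is written $f \mapsto f[(1-q)X]$, and its inverse is $f \mapsto f[X/(1-q)]$.

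For a finite module $M$ over a local ring, put
\begin{equation*}
  \Phi(M) := \sum_{M = M_0 \supseteq M_1 \supseteq \cdots} \ \prod_{i \geq 0} X_i^{\ell(M_i/M_{i+1})},
\end{equation*}
where $\ell$ is the length and the sum runs over all chains of submodules that reach $0$. Over a discrete valuation ring, $\Phi(M)$ is symmetric because the Hall algebra is commutative. The functions $\widetilde H_\lambda := \Phi(\bigoplus_i \cO/\pi^{\lambda_i})$ are the modified Hall--Littlewood polynomials, and they form a basis of the symmetric functions over $\Q$; see \cite[Chapters II and III]{macdonald}. For a matrix $\bar y \in \Mat_n(k)$, we define $\Phi(\bar y)$ by the same sum over chains of $\bar y$-stable subspaces of $k^n$, with dimensions in place of lengths. It is symmetric by primary decomposition.

For a sequence of integers $\alpha = (\alpha_0 \leq \cdots \leq \alpha_{n-1})$, put
\begin{equation*}
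  |\alpha| := \sum_j \alpha_j \qquad\text{and}\qquad h_\alpha := \prod_{i \in \Z} h_{\#\{j \,:\, \alpha_j = i\}}.
\end{equation*}
Let $s = a/b > 0$ be a fraction in lowest terms. For $m \geq 1$, let $\Dyck_s(m)$ be the set of such sequences of length $n = bm$ with $0 \leq \alpha_j \leq js$ for all $j$. These are the rational Dyck paths. The maximum of $|\alpha|$ on this set is
\begin{equation} \label{delta}
  \delta_s(m) := \sum_{j=0}^{bm-1} \lfloor js \rfloor = \frac{abm^2 - (a+b-1)m}{2}.
\end{equation}
\begin{defn} \label{def:operators}
  Consider symmetric functions with coefficients in $\Q(q)$, where $q$ is for the moment an indeterminate.
  \begin{itemize}
   \item[i)] $\varphi_s$ is the $\Q(q)$-algebra endomorphism given by
    \begin{equation*}
      \varphi_s(h_m) := \sum_{\alpha \in \Dyck_s(m)} q^{|\alpha| - \delta_s(m)}\, h_\alpha .
    \end{equation*}
   \item[ii)] For $e \geq 1$, $\psi_e$ is the ring endomorphism with $X_i \mapsto X_i^e$ and $q \mapsto q^e$.
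  \end{itemize}
\end{defn}
In a formula involving several of these operators, $q$ is given its numerical value after all of them have been applied.

\begin{lemma} \label{positive}
  Each operator $\varphi_s \psi_e$ preserves the set of linear combinations of the $h_\lambda$ with coefficients in $\Q_{\geq 0}[q^{-1}]$.
\end{lemma}
\begin{proof}
  The function $\psi_e(h_\lambda)$ is a non-negative combination of the $p_\mu$. So it suffices to show that $\varphi_s(p_m)$ lies in this set. We follow \cite{bizley}, and cut a sequence $\alpha \in \Dyck_s(m)$ at the indices $j$ with $\alpha_j = js$. The weight $q^{|\alpha|-\delta_s(m)} h_\alpha$ is the product of the weights of the pieces. Hence $\sum_{m \geq 0} \varphi_s(h_m) t^m = (1 - \Pi(t))^{-1}$, where $\Pi(t)$ is the generating series of the sequences that cannot be cut further. Taking logarithms gives
  \begin{equation*}
    \sum_{m \geq 1} \varphi_s(p_m)\, t^m/m = \sum_{j \geq 1} \Pi(t)^j/j. \qedhere
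  \end{equation*}
\end{proof}

\subsection{Lattice chains} \label{subsec:chains}
A \emph{type} is a triple $\tau = (r,c,\mu)$, where $r \geq 1$ and $c \geq 0$ are integers and $\mu = (\mu_i)_{i \in \Z/r}$ consists of non-negative integers with sum $n$. Its \emph{level} is $c/r$. A \emph{chain} of type $\tau$ is a family $L = (L_i)_{i \in \Z}$ of lattices in $F^n$ with
\begin{equation*}
  L_i \supseteq L_{i+1}, \qquad L_{i+r} = \pi L_i, \qquad \ell(L_i/L_{i+1}) = \mu_i.
\end{equation*}
It is \emph{adapted} to $y \in \Mat_n(F)$ if $y L_i \subseteq L_{i+c}$ for all $i$. The group $G_n$ acts transitively on the chains of type $\tau$, with compact open stabilisers $G_L$.

By an \emph{invariant measure} we mean a positive Radon measure $\theta$ on $\Mat_n(F)$ that is invariant under conjugation. We put
\begin{equation*}
  N_\theta(\tau) := \theta\{ y : L \text{ is adapted to } y\} / \vol G_L .
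\end{equation*}
For $c=0$, the set in the numerator is a parahoric subalgebra.
\begin{defn} \label{def:ch}
  The \emph{symmetric function of $\theta$} is
  \begin{equation*}
    \ch(\theta) := \frac{1}{\vol K_n} \int_{\Mat_n(\cO)} \Phi(y \bmod \pi)\, d\theta(y).
  \end{equation*}
  Equivalently, the coefficient of $X_0^{\mu_0} \cdots X_{r-1}^{\mu_{r-1}}$ in $\ch(\theta)$ is $N_\theta(r,0,\mu)$.
\end{defn}
Call $\gamma \in \Mat_n(F)$ \emph{regular} if its characteristic polynomial is squarefree, and \emph{elliptic} if it is irreducible. For regular $\gamma$, let $dt$ be the Haar measure on $F[\gamma]$ that gives volume $1$ to the $\cO$-span of $1, \gamma, \dots, \gamma^{n-1}$. We equip $T := F[\gamma]^\times$ with the measure $dt/|\det t|$. The \emph{orbital integral} of $\gamma$ is the invariant measure
\begin{equation*}
  \Orb_\gamma(f) := \int_{T \backslash G_n} f(g^{-1} \gamma g)\, dg .
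\end{equation*}
Up to normalisation, $\ch(\Orb_\gamma)$ is the master symmetric function of \cite{KT}.

Call $y \in \Mat_n(F)$ \emph{isoclinic of slope $s = a/b$} if all its eigenvalues have valuation $s$. This forces $n = bm$ for an integer $m$.
\begin{lemma} \label{level}
  Let $y$ be isoclinic of slope $s$, and let $L$ be an adapted chain of type $(r,c,\mu)$. Then $c/r \leq s$. If $c/r = s$, then $y L_i = L_{i+c}$ for all $i$.
\end{lemma}
\begin{proof}
  We have $y^r L_i \subseteq y^{r-1} L_{i+c} \subseteq \cdots \subseteq L_{i+rc} = \pi^c L_i$. The index of the first lattice in the last is $q^{n(rs-c)}$.
\end{proof}
For a sequence $\nu = (\nu_0, \dots, \nu_{l-1})$ of non-negative integers with sum $m$, let
\begin{equation*}
  \tau_\nu := \big( bl,\ al,\ (\nu, \dots, \nu) \big),
\end{equation*}
with $\nu$ repeated $b$ times. This type has level $s$. If $\theta$ is concentrated on the isoclinic matrices of slope $s$, we define $\ch_s(\theta)$ to be the homogeneous power series of degree $m$ in which $X_0^{\nu_0} \cdots X_{l-1}^{\nu_{l-1}}$ has coefficient $N_\theta(\tau_\nu)$. By Lemma \ref{level}, appending a zero to $\nu$ does not change this number.

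\subsection{Parabolic induction}
Let $F^n = V_1 \oplus V_2$ with $V_i = F^{n_i}$. Let $P \subseteq G_n$ be the stabiliser of $V_1$, with Lie algebra
\begin{equation*}
  \fp = \Mat_{n_1}(F) \times \Mat_{n_2}(F) \times \Hom(V_2,V_1).
\end{equation*}
The last factor carries the Haar measure $dU$ for which the integral matrices have volume $1$. Given invariant measures $\theta_1$ and $\theta_2$ on the first two factors, put $\theta_\fp := \theta_1 \otimes \theta_2 \otimes dU$. The \emph{induced measure} is
\begin{equation*}
  (\theta_1 * \theta_2)(f) := \frac{1}{\vol K_{n_1} \vol K_{n_2}} \int_{K_n} \int_{\fp} f(g^{-1} y g)\, d\theta_\fp(y)\, dg .
\end{equation*}
Since $P$ scales $\theta_\fp$ by its modulus character, this is the integral of a density on $P \backslash G_n$. In particular, $\theta_1 * \theta_2$ is invariant. Iterating the operation gives the analogous formula with any number of blocks.

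\begin{lemma} \label{multiplicative}
  \begin{itemize}
   \item[i)] $\ch(\theta_1 * \theta_2) = \ch(\theta_1) \ch(\theta_2)$.
   \item[ii)] If $\theta_1$ and $\theta_2$ are concentrated on the isoclinic matrices of slope $s$, then
    \begin{equation*}
      \ch_s(\theta_1 * \theta_2) = q^{-s n_1 n_2} \ch_s(\theta_1) \ch_s(\theta_2).
    \end{equation*}
  \end{itemize}
\end{lemma}
\begin{proof}
  By the Iwasawa and Bruhat decompositions, the $P$-orbits on chains of type $(r,c,\mu)$ correspond to the decompositions $\mu = \mu' + \mu''$. The orbit belonging to $(\mu',\mu'')$ contains a direct sum $L' \oplus L''$ of chains in $V_1$ and $V_2$. Let $\Hom_c \subseteq \Hom(V_2,V_1)$ consist of the maps that send each $L_i''$ into $L'_{i+c}$. The elements of $\fp$ to which $L' \oplus L''$ is adapted have off-diagonal block in $\Hom_c$, and the stabiliser of this chain in $P$ is $(G_{L'} \times G_{L''}) \ltimes \Hom_0$. Splitting the integral over $P \backslash G_n$ into these orbits gives
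  \begin{equation*}
    N_{\theta_1 * \theta_2}(r,c,\mu) = \sum_{\mu' + \mu'' = \mu} N_{\theta_1}(r,c,\mu')\, N_{\theta_2}(r,c,\mu'')\, \frac{\vol \Hom_c}{\vol \Hom_0}.
  \end{equation*}
  The case $c=0$ is (i).

  For (ii), take $(r,c,\mu) = \tau_\nu$ and consider a nonzero term. By Lemma \ref{level}, $\mu'$ and $\mu''$ are invariant under the shift by $al$, so they have period $l$. The same lemma provides an isoclinic $y_1$ with $y_1 L_i' = L'_{i+c}$. Therefore $\Hom_c = y_1 \Hom_0$, and the ratio of volumes is $|\det y_1|^{n_2} = q^{-sn_1n_2}$.
\end{proof}

\begin{lemma} \label{descent}
  If $\gamma = \gamma_1 \oplus \gamma_2$ is regular, then $\Orb_\gamma = \Orb_{\gamma_1} * \Orb_{\gamma_2}$.
\end{lemma}
\begin{proof}
  This is the usual parabolic descent; we check the constant. Let $\varrho$ be the resultant of the characteristic polynomials of $\gamma_1$ and $\gamma_2$. Write $\Orb_\gamma$ by means of the Iwasawa decomposition. For a block diagonal conjugate $y$ of $\gamma$, the map $U \mapsto (1+U)^{-1} y (1+U) - y$ on $\Hom(V_2,V_1)$ is linear with determinant $\pm\varrho$. This change of variables contributes the factor $|\varrho|^{-1}$. It cancels against the measure on $F[\gamma] = F[\gamma_1] \times F[\gamma_2]$, which is $|\varrho|^{-1}$ times the product measure.
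\end{proof}

\section{The case of Haar measure} \label{sec:haar}
For $n, d \geq 1$, let $\Theta_{n,d}$ be the restriction of Haar measure on $\Mat_n(F)$ to the isoclinic matrices of slope $d/n$. In this section we compute both symmetric functions of $\Theta_{n,d}$. The first subsection treats all topologically nilpotent matrices with $v(\det y) = d$ at once. The second separates them according to their Newton polygon.

\subsection{Matrices with determinant of given valuation}
Let $\Xi_{n,d}$ be the restriction of Haar measure to the topologically nilpotent matrices $y$ with $v(\det y) = d$.
\begin{lemma} \label{allpaths}
  We have
  \begin{equation*}
    \ch(\Xi_{n,d}) = \sum_{0 = \alpha_0 \leq \cdots \leq \alpha_{n-1} < d} q^{|\alpha| - nd}\, h_\alpha .
  \end{equation*}
\end{lemma}
\begin{proof}
  A lattice of rank $\rho$ has $h_j(1,q,\dots,q^{\rho-1})$ sublattices of colength $j$. Hence, for $e \geq 0$, the matrices in $\Mat_\rho(\cO)$ with $v(\det) \leq e$ have volume
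  \begin{equation*}
    \vol K_\rho \cdot \sum_{j \leq e} h_j(q^{-1}, \dots, q^{-\rho}) = \vol K_\rho \cdot h_e(1, q^{-1}, \dots, q^{-\rho}) = \prod_{i=1}^{\rho} (1 - q^{-e-i}).
  \end{equation*}
  Let $\bar y \in \Mat_n(k)$ be nilpotent of corank $\rho$. For a random lift $y$ of $\bar y$, the Schur complement of a maximal invertible minor is uniformly distributed in $\pi \Mat_\rho(\cO)$. So $v(\det y) \leq d$ holds with probability $\prod_{i=0}^{\rho-1} (1-q^{i-d})$.

  This is also the probability that $d$ random vectors span the cokernel of $\bar y$, that is, generate $k^n$ as a $k[[t]]$-module with $t$ acting by $\bar y$. The group $\GL_n(k)$ acts freely on the pairs consisting of a nilpotent $\bar y$ and a generating $d$-tuple. Its orbits correspond to the submodules $M \subseteq k[[t]]^d$ of colength $n$. Therefore
  \begin{equation*}
    \sum_{d' \leq d} \ch(\Xi_{n,d'}) = q^{-nd} \sum_M \Phi\big(k[[t]]^d/M\big) = q^{-nd} \sum_{|\lambda| = n} h_\lambda(1,q,\dots,q^{d-1})\, m_\lambda .
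  \end{equation*}
  By the Cauchy identity, the last sum is the part of degree $n$ in $\prod_{i=0}^{d-1} \sum_{j \geq 0} q^{ij} h_j$. This is the sum of $q^{|\alpha|} h_\alpha$ over all $0 \leq \alpha_0 \leq \cdots \leq \alpha_{n-1} < d$. Subtracting the same formula for $d-1$ removes exactly the terms with $\alpha_0 > 0$.
\end{proof}

\subsection{Isoclinic matrices}
\begin{prop} \label{prop:haar}
  Let $s = a/b > 0$, $n = bm$ and $d = am$. Then
  \begin{itemize}
   \item[i)] $\ch_s(\Theta_{n,d}) = q^{-nd}\, h_m$;
   \item[ii)] $\ch(\Theta_{n,d}) = q^{\delta_s(m) - nd}\, \varphi_s(h_m)$.
  \end{itemize}
\end{prop}
\begin{proof}
  i) Let $L$ be a chain of type $\tau_\nu = (r,c,\mu)$. The shifted chain $(L_{i+c})_i$ has the same type, so it equals $\beta L$ for some $\beta \in G_n$. We have $v(\det \beta) = d$. Every $y \in \beta G_L$ satisfies $\pi^{-a} y^b \in G_L$, so it is isoclinic of slope $s$. By Lemma \ref{level}, these are all the isoclinic matrices to which $L$ is adapted. Thus $N_{\Theta_{n,d}}(\tau_\nu) = |\det \beta|^n = q^{-nd}$ for every $\nu$.

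  ii) A Newton polygon with positive slopes and end point $(n,d)$ is a sequence of pairs of positive integers $(n_1,d_1), \dots, (n_t,d_t)$ with sum $(n,d)$ and $d_1/n_1 > \cdots > d_t/n_t$. A matrix with this Newton polygon preserves a unique flag whose $i$th graded piece is isoclinic of slope $d_i/n_i$. Let $P$ be the standard parabolic subgroup with blocks $n_i$, and let $\fp^\circ \subseteq \fp$ be the open subset where the diagonal blocks have these slopes. Then conjugation maps $G_n \times^P \fp^\circ$ bijectively onto the set of matrices with this Newton polygon. Its Jacobian at $y$ is the determinant of $\mathrm{ad}(y)$ on $\Mat_n(F)/\fp$, which has valuation $\sum_{i<j} n_i d_j$. Using Lemma \ref{multiplicative}(i), we get
  \begin{equation} \label{HN}
    \ch(\Xi_{n,d}) = \sum q^{-\sum_{i<j} n_i d_j} \prod_i \ch(\Theta_{n_i,d_i}),
  \end{equation}
  summed over all such polygons. By induction on $n$, these equations determine the functions $\ch(\Theta_{n,d})$. So it suffices to show that the claimed values
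  \begin{equation*}
    \sum_{\alpha \in \Dyck_s(m)} q^{|\alpha|-nd}\, h_\alpha
  \end{equation*}
  satisfy them.

  Take a sequence $\alpha$ as in Lemma \ref{allpaths}, and put $\alpha_n := d$. The upper boundary of the convex hull of the points $(j,\alpha_j)$ is a Newton polygon as above; its slopes are positive because $\alpha_{n-1} < d$. Cut $\alpha$ at the vertices, and subtract from each piece its first entry. The $i$th piece $\alpha^{(i)}$ is a Dyck path of slope $d_i/n_i$ and length $n_i$. Every tuple of such Dyck paths arises from exactly one $\alpha$. Since $\alpha$ increases strictly at each vertex, $h_\alpha = \prod_i h_{\alpha^{(i)}}$. Finally $|\alpha| = \sum_i |\alpha^{(i)}| + \sum_{i<j} d_i n_j$, which means
  \begin{equation*}
    |\alpha| - nd = \sum_i \big( |\alpha^{(i)}| - n_i d_i \big) - \sum_{i<j} n_i d_j .
  \end{equation*}
  Together with Lemma \ref{allpaths}, this gives \eqref{HN} for the claimed values.
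\end{proof}

\begin{cor} \label{testfamily}
  For every partition $\lambda$ of $m$, there is an invariant measure $\theta_\lambda$ on the isoclinic matrices of slope $s$ in $\Mat_{bm}(F)$ such that $\ch_s(\theta_\lambda)$ is a nonzero multiple of $h_\lambda$ and
  \begin{equation*}
    \ch(\theta_\lambda) = q^{\delta_s(m)}\, \varphi_s\big( \ch_s(\theta_\lambda) \big).
  \end{equation*}
\end{cor}
\begin{proof}
  Take $\theta_\lambda := \Theta_{b\lambda_1,a\lambda_1} * \Theta_{b\lambda_2,a\lambda_2} * \cdots$. The claim follows from Proposition \ref{prop:haar} and Lemma \ref{multiplicative}, because $\delta_s(m) = \sum_i \delta_s(\lambda_i) + ab \sum_{i<j} \lambda_i \lambda_j$ by \eqref{delta}.
\end{proof}

\section{The case of one blow-up} \label{sec:slope}
Subsection \ref{subsec:planar} introduces the orders that we use in place of matrices, and their weighted blow-ups. In Subsection \ref{subsec:raising} we prove linear relations among counts of lattice chains. They hold with the same coefficients for these orders and for invariant measures. The measures of Corollary \ref{testfamily} then identify the effect of a blow-up, which is stated as Corollary \ref{blowup}.

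\subsection{Planar orders} \label{subsec:planar}
Let $V$ be a non-archimedean local field, with valuation $v_V$ and valuation ring $\cO_V$. An \emph{order} is an open subring $R \subseteq \cO_V$. It is local, and $R^\times = R \cap \cO_V^\times$. When an order is under discussion in this section, $\fm$ denotes its maximal ideal, $k$ its residue field, and $q$ the cardinality of $k$.

An \emph{$R$-lattice} is a compact open $R$-submodule of $V$. There are finitely many $R$-lattices modulo $V^\times$, since every class has a member between $\cO_V$ and the conductor of $R$. We equip $V^\times$ with the measure $dt/|t|$, where $dt$ is the Haar measure on $V$ with $\vol R = 1$.

\begin{defn}
  A \emph{planar pair} $(R,x)$ consists of an order $R$ and an element $x \neq 0$ such that $\fm = (x,y)$ for some $y$. Its \emph{degree} is $n := \ell(R/xR)$, and its symmetric function is
  \begin{equation*}
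    \ch(R,x) := \sum_{L} \frac{\Phi(L/xL)}{\vol \Aut(L)} .
  \end{equation*}
  Here $L$ runs over the $R$-lattices modulo $V^\times$, and $\Aut(L) \subseteq V^\times$ is the stabiliser.
\end{defn}
Note that $\ell(L/xL) = n$ for every $R$-lattice $L$, as $[L : xL] = |x|^{-1}$. If $n = 1$, then $\fm = xR$, so $R = \cO_V$ and
\begin{equation} \label{degree1}
  \ch(R,x) = h_1/(1-q^{-1}).
\end{equation}

Given a planar pair, choose $y \neq 0$ with $\fm = (x,y)$. Write the \emph{slope} $s := v_V(y)/v_V(x)$ in lowest terms as $a/b$, and choose integers $u,w$ with $ub + wa = 1$. Put
\begin{equation*}
  x' := x^u y^w, \qquad z := y^b/x^a, \qquad R' := R[x',z].
\end{equation*}
Since $v_V(x') = v_V(x)/b$ and $v_V(z) = 0$, the ring $R'$ is an order and $z$ is a unit in it. We call $(R',x')$ the \emph{blow-up} of $(R,x)$ along $y$. Let $e$ be the degree of its residue field over $k$.

\begin{lemma} \label{index}
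  \begin{itemize}
   \item[i)] $(R',x')$ is a planar pair, and its degree $n'$ satisfies $n = ben'$.
   \item[ii)] $[R' : R] = q^{\delta_s(m)}$, where $m := n/b$.
  \end{itemize}
\end{lemma}
\begin{proof}
  i) We have
  \begin{equation} \label{toric}
    x = x'^{\,b} z^{-w} \qquad\text{and}\qquad y = x'^{\,a} z^{u}.
  \end{equation}
  Hence $\fm \subseteq x'R'$, and $R'/x'R'$ is a local $k$-algebra generated by $z$. So its maximal ideal is principal. Its dimension $en'$ equals $n/b$ because $|x| = |x'|^b$.

  ii) Fix representatives for $k$ in $R$, including $0$. Since the maximal ideal of $R/xR$ is generated by $y$, every element of $R$ is a convergent series in the monomials $x^i y^j$ with $i \geq 0$ and $0 \leq j < n$, with these representatives as coefficients.

  Now allow all $i \in \Z$. For each $l \geq 0$, there are exactly $m$ pairs $(i,j)$ with $0 \leq j < n$ and $bi + aj = l$. The corresponding monomials are $x'^{\,l}$ times $m$ consecutive powers of the unit $z$. They form a $k$-basis of $x'^{\,l} R'/x'^{\,l+1} R'$ by the proof of (i). So every element of $R'$ has a unique expansion in the monomials with $0 \leq j < n$ and $bi + aj \geq 0$, and it lies in $R$ if and only if no monomial with $i < 0$ occurs. The number of these extra monomials is $\sum_{j<n} \lfloor aj/b \rfloor = \delta_s(m)$. Counting modulo a high power of $x'$ gives the index.
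\end{proof}

\subsection{Raising the level} \label{subsec:raising}
We fix $q$, a slope $s = a/b > 0$, and $n = bm$. We treat two settings in parallel.
\begin{itemize}
 \item[(A)] $(R,x)$ is a planar pair of degree $n$, and $y$ is an element of slope $s$ with $\fm = (x,y)$. Lattices are $R$-lattices, $G = V^\times$, and $\theta$ is the unit mass at $y$.
 \item[(B)] $x = \pi$, lattices are $\cO$-lattices in $F^n$, $G = G_n$, and $\theta$ is an invariant measure concentrated on the isoclinic matrices $y$ of slope $s$.
\end{itemize}
In both settings the residue field has $q$ elements, and we identify it with a fixed field $k$. Chains and adapted chains in setting (A) are defined as in Subsection \ref{subsec:chains}, with $x$ in place of $\pi$. Lemma \ref{level} holds with the same proof. We put
\begin{equation*}
  N(\tau) := \sum_{L \bmod G} \theta\{ y : L \text{ is adapted to } y \}/\vol G_L ,
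\end{equation*}
where $L$ runs over the chains of type $\tau$. In setting (B) this is $N_\theta(\tau)$. As before, the numbers $N(r,0,\mu)$ and $N(\tau_\nu)$ are the coefficients of power series $\ch$ and $\ch_s$. In setting (A) we have $\ch = \ch(R,x)$. A linear relation between such counts is called \emph{universal} if its coefficients are complex numbers that are the same in all instances of (A) and (B) with the given $q$, $s$ and $n$.

Let $L$ be an adapted chain of type $\tau = (r,c,\mu)$ with $c > 0$. Then $x$ and $y$ annihilate $W_i := L_i/L_{i+1}$. So $W_i$ is a $k$-vector space, and its subspaces correspond to the lattices between $L_i$ and $L_{i+1}$. We identify $W_i$ with $W_{i+r}$ by means of $x$. Then
\begin{equation*}
  \gr(L,y) := \bigoplus_{i \in \Z/r} W_i
\end{equation*}
is a graded vector space on which $y$ induces an endomorphism of degree $c$. For a function $g$ on isomorphism classes of such objects, let $N(\tau,g)$ be defined like $N(\tau)$, but with each pair $(L,y)$ weighted by $g(\gr(L,y))$.

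We will use the following rule three times. Suppose that forgetting certain lattices turns adapted chains of type $\tau'$ into adapted chains of type $\tau$, and that exactly $g(\gr(L,y))$ of them lie over a given $L$. Then
\begin{equation} \label{unfold}
  N(\tau') = N(\tau,g).
\end{equation}
Indeed, $\theta$ is $G$-invariant, and the $G_L$-orbit of a chain $L'$ over $L$ has $\vol G_L/\vol G_{L'}$ elements.

Call $g$ an \emph{incidence function} if it counts the ways of choosing in each $W_i$ a flag with prescribed dimensions, subject to conditions of the following form: $y$ maps a prescribed member of the flag in $W_i$ into a prescribed member of the flag in $W_{i+c}$.

\begin{lemma} \label{reduce}
  Let $\tau = (r,c,\mu)$ be a type with $c > 0$. There are a type $\tau_0 = (r_0,c_0,\mu^0)$ and an incidence function $g$, both depending only on $\tau$, such that
  \begin{equation*}
    r_0 \leq n, \qquad c_0/r_0 \geq c/r, \qquad N(\tau) = N(\tau_0,g).
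  \end{equation*}
\end{lemma}
\begin{proof}
  Define $\sigma: \Z \to \Z$ by $\sigma(0) = 0$ and $\sigma(i+1) = \sigma(i) + \mu_i$. Its image $I$ satisfies $I + n = I$. We remove repetitions from a chain by writing $M_{\sigma(i)} := L_i$. For $j \in I$ put $\eta(j) := \sigma(i+c)$, where $i$ is the largest integer with $\sigma(i) = j$. The map $\eta: I \to I$ is non-decreasing and commutes with adding $n$. The chain is adapted if and only if
  \begin{equation} \label{eta}
    y M_j \subseteq M_{\eta(j)} \qquad\text{for all } j \in I.
  \end{equation}

  Let $I_0 \subseteq I$ be the preimage of the set of periodic points of $\eta$ on the finite set $I/n\Z$. It is nonempty, and $r_0 := \#(I_0/n\Z)$ is at most $n$. The restriction of $\eta$ to $I_0$ is an increasing bijection. So it moves every element of $I_0$ by the same number $c_0$ of places. From $\eta(\sigma(i)) \geq \sigma(i+c)$ we get $\eta^t(\sigma(i)) \geq \sigma(i+tc)$ for all $t \geq 1$. Taking $\sigma(i) \in I_0$, dividing by $tn$ and letting $t \to \infty$ shows $c_0/r_0 \geq c/r$.

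  After numbering $I_0$ by $\Z$, the lattices $M_j$ with $j \in I_0$ form an adapted chain of some type $\tau_0 = (r_0,c_0,\mu^0)$. The other lattices amount to flags in its graded pieces. If $j < j'$ are consecutive in $I_0$, then so are $\eta(j) < \eta(j')$, and $\eta$ maps $I \cap [j,j']$ into $[\eta(j),\eta(j')]$. So the remaining conditions in \eqref{eta} are incidence conditions on these flags. Now apply \eqref{unfold}.
\end{proof}

\begin{lemma} \label{raise}
  Let $\tau = (r,c,\mu)$ be a type with $c > 0$, and let $g$ be an incidence function.
  \begin{itemize}
   \item[i)] If $c/r > s$, then $N(\tau,g) = 0$.
   \item[ii)] If $c/r < s$, then $N(\tau,g)$ is a universal linear combination of numbers $N(\tau')$ for types $\tau'$ of level greater than $c/r$.
   \item[iii)] If $c/r = s$, then $N(\tau,g)$ is a universal linear combination of the numbers $N(\tau_\nu)$.
  \end{itemize}
\end{lemma}
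\begin{proof}
  Part (i) follows from Lemma \ref{level}.

  ii) The element $y^r x^{-c}$ is topologically nilpotent, so $y$ is nilpotent on $W = \gr(L,y)$. Let $W'$ be any graded vector space of dimension $\mu$ with a nilpotent endomorphism $y$ of degree $c$. By the graded Jordan normal form, $W'$ is determined up to isomorphism by the graded dimensions of the kernels of the powers of $y$. Let $g_{W'}(W)$ be the number of graded flags
  \begin{equation*}
    W = W^0 \supseteq W^1 \supseteq \cdots \supseteq W^n = 0, \qquad y W^j \subseteq W^{j+1},
  \end{equation*}
  in which $W^j$ has the same graded dimension as $\ker(y^{n-j} \,|\, W')$. Any such flag satisfies $W^j \subseteq \ker(y^{n-j} \,|\, W)$. Hence $g_{W'}(W') = 1$, and $g_{W'}(W) = 0$ unless all these kernels are at least as large in $W$ as in $W'$, in every degree. So the functions $g_{W'}$ form a unitriangular basis of the functions on nilpotent isomorphism classes. We may therefore replace $g$ by one of them.

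  Given a flag as above, let $L'_{in+j}$ be the preimage of $W^j \cap W_i$ in $L_i$, for $0 \leq j < n$. This identifies the flags counted by $g_{W'}$ with the adapted chains $L'$ of a fixed type $\tau' = (rn, cn+1, \mu')$ that satisfy $L'_{in} = L_i$. So $N(\tau,g_{W'}) = N(\tau')$ by \eqref{unfold}, and $(cn+1)/rn > c/r$.

  iii) Write $r = bl$ and $c = al$. By Lemma \ref{level}, all maps $y: W_i \to W_{i+c}$ are bijective. So we may assume that $\mu$ has period $l$. The graded pieces fall into $l$ cycles of length $b$, represented by $W_0, \dots, W_{l-1}$. Going once around the $i$th cycle gives an automorphism $z_i$ of $W_i$.

  Use $y$ to transport all flags in this cycle to $W_i$. Then $g = \prod_i g_i(z_i)$, where $g_i(z_i)$ counts tuples $(f_0, \dots, f_{b-1})$ of flags in $W_i$ with prescribed incidences between $f_j$ and $f_{j+1}$ for $0 \leq j < b$; here $f_b := z_i^{-1} f_0$. Each incidence relation defines a $\GL(W_i)$-equivariant operator between spaces of functions on flags. If $T_i$ is the composition of these $b$ operators, then $g_i(z_i)$ is the trace of $T_i$ composed with the action of $z_i$. Hence $g_i$ is a linear combination of the irreducible characters that occur in the permutation representation on complete flags. By Steinberg \cite{steinberg}, each of these characters is an integral linear combination of the permutation characters on partial flags.

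  So we may assume that $g_i(z_i)$ is the number of $z_i$-stable flags in $W_i$ with prescribed dimensions. A choice of such flags extends uniquely, by means of $y$, to flags in all graded pieces. It is therefore the same as an adapted refinement of $L$ of a fixed type $\tau_\nu$. Now \eqref{unfold} applies again.
\end{proof}

\begin{prop} \label{universal}
  Every coefficient of $\ch$ is a universal linear combination of coefficients of $\ch_s$.
\end{prop}
\begin{proof}
  Let $M \neq 0$ be a finite module over $R$ in setting (A), or over $\cO[y]$ in setting (B). In both cases the maximal ideal is $\fm = (x,y)$. Give a proper submodule $M' \supseteq \fm M$ of colength $j$ the weight $(-1)^{j-1} q^{j(j-1)/2}$. These weights add up to $1$, by the $q$-binomial theorem applied to $M/\fm M$. Iterating, we get
  \begin{equation*}
    1 = \sum \ \prod_i (-1)^{j_i-1} q^{j_i(j_i-1)/2}, \qquad j_i := \ell(M_i/M_{i+1}),
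  \end{equation*}
  summed over all flags $M = M_0 \supsetneq M_1 \supsetneq \cdots \supsetneq 0$ with $\fm M_i \subseteq M_{i+1}$. Apply this to the graded pieces of an adapted chain of type $(r,0,\mu)$. It expresses $N(r,0,\mu)$ as a universal linear combination of numbers $N(r',1,\mu')$.

  These types have positive level, so we can apply Lemmas \ref{reduce} and \ref{raise} alternately. The levels produced by Lemma \ref{reduce} have denominator at most $n$, and they increase strictly from one round to the next. So after finitely many rounds, every term has reached case (i) or (iii) of Lemma \ref{raise}.
\end{proof}

\subsection{The effect of a blow-up}
\begin{prop} \label{prop:slope}
  In either setting, if $\ch_s$ is symmetric, then
  \begin{equation*}
    \ch = q^{\delta_s(m)}\, \varphi_s(\ch_s).
  \end{equation*}
\end{prop}
\begin{proof}
  Take the measures $\theta_\lambda$ of Corollary \ref{testfamily} over the local field $k((t))$. Since the $h_\lambda$ form a basis, we can write $\ch_s = \sum_\lambda a_\lambda \ch_s(\theta_\lambda)$ with constants $a_\lambda$. Proposition \ref{universal} then gives $\ch = \sum_\lambda a_\lambda \ch(\theta_\lambda)$. The required identity holds for each $\theta_\lambda$.
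\end{proof}

\begin{cor} \label{blowup}
  Let $(R',x')$ be a blow-up of the planar pair $(R,x)$, with slope $s$ and residue degree $e$. Then
  \begin{equation*}
    \ch(R,x) = \varphi_s\big( \ch(R',x')(X_0^e, X_1^e, \dots) \big).
  \end{equation*}
\end{cor}
\begin{proof}
  An adapted chain of type $\tau_\nu$ satisfies $xL_i = L_{i+bl}$ and $yL_i = L_{i+al}$. Hence $zL_i = L_i$ and $x'L_i = L_{i+l}$, so the $L_i$ are $R'$-lattices. Conversely, every chain of $R'$-lattices with $x'L_i = L_{i+l}$ satisfies the first two equations, by \eqref{toric}. Lengths over $R$ are $e$ times lengths over $R'$. By Lemma \ref{index}(ii), the measure on $V^\times$ defined by $R$ is $q^{\delta_s(m)}$ times the measure defined by $R'$. Thus
  \begin{equation*}
    \ch_s = q^{-\delta_s(m)} \ch(R',x')(X_0^e, X_1^e, \dots).
  \end{equation*}
  This is symmetric because $R'/x'R'$ is a local quotient of $k[z]$. Now apply Proposition \ref{prop:slope}.
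\end{proof}

\section{The general case} \label{sec:general}
We return to matrices over $F$, so $q$ is again the cardinality of $\cO/\pi$. Subsection \ref{subsec:slopes} attaches to an elliptic element the slopes and residue degrees that enter the formula. Subsection \ref{subsec:germs} relates the germs of $\gamma$ to $\ch(\Orb_\gamma)$, and the last subsection contains the main theorem.

\subsection{The slopes of an elliptic element} \label{subsec:slopes}
Let $\gamma$ be elliptic and integral, meaning that its characteristic polynomial has coefficients in $\cO$. Put $V := F[\gamma]$. Then $(R_0,x_0) := (\cO[\gamma], \pi)$ is a planar pair, because $R_0/\pi R_0$ is generated by one element over $k$. Let $e_0$ be the degree of its residue field over $k$.

As long as $(R_{i-1},x_{i-1})$ has degree $n_{i-1} > 1$, let $(R_i,x_i)$ be any blow-up of it. Denote its slope by $s_i = a_i/b_i$ and its residue degree by $e_i$, and put $m_i := n_{i-1}/b_i$. If $m_i = 1$, then $n_i = 1$. If $m_i > 1$, then $\delta_{s_i}(m_i) > 0$, so $R_i$ is strictly larger than $R_{i-1}$. Since $\cO_V/R_0$ is finite, the process ends with a pair $(R_N,x_N)$ of degree $1$, and $R_N = \cO_V$.
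\begin{defn}
  We call $(e_0;\, s_1,e_1;\, \dots;\, s_N,e_N)$ a \emph{slope sequence} of $\gamma$.
\end{defn}
To compute one, take $y$ in the first step to be a lift of the minimal polynomial of the residue class of $\gamma$, evaluated at $\gamma$. In each later step, do the same with the unit $z$ of the preceding step in place of $\gamma$. Lemma \ref{index} gives
\begin{equation} \label{totalindex}
  [\cO_V : \cO[\gamma]] = q^\delta, \qquad \delta := \sum_{i=1}^N e_0 \cdots e_{i-1}\, \delta_{s_i}(m_i).
\end{equation}
This algorithm and this index formula are variants of those of MacLane \cite{maclane} and of Gu\`ardia, Montes and Nart \cite{GMN}.

\subsection{Nilpotent orbits and germs} \label{subsec:germs}
Let $\Delta_m$ be the unit mass at $0 \in \Mat_m(F)$. For a partition $\lambda$ of $n$, put
\begin{equation*}
  \Delta_\lambda := \Delta_{\lambda_1} * \Delta_{\lambda_2} * \cdots .
\end{equation*}
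This is an invariant measure on the nilpotent orbit whose Jordan type is conjugate to $\lambda$; see \cite{howe}. Let $\pi_*$ denote the push-forward of measures under $y \mapsto \pi y$. We use Shalika's theorem in the following form; see \cite{shalika, howe}, and \cite{lemaire} for positive characteristic. For every regular semisimple $\gamma$, there are unique numbers $\Gamma_\lambda(\gamma)$ such that, for each locally constant function $f$ with compact support,
\begin{equation} \label{germs}
  (\pi_*^j \Orb_\gamma)(f) = \sum_\lambda \Gamma_\lambda(\gamma)\, (\pi_*^j \Delta_\lambda)(f) \qquad\text{for all large } j.
\end{equation}
These are the \emph{Shalika germs}, extended to all regular semisimple elements by homogeneity. The definitions give
\begin{equation*}
  \pi_* \Orb_\gamma = q^{n(n-1)/2}\, \Orb_{\pi\gamma} \qquad\text{and}\qquad \pi_* \Delta_\lambda = q^{\sum_{i<j} \lambda_i \lambda_j} \Delta_\lambda .
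\end{equation*}
Hence $\Gamma_\lambda(\pi\gamma) = q^{-\sum_i \lambda_i(\lambda_i-1)/2}\, \Gamma_\lambda(\gamma)$, and it is enough to know the germs of topologically nilpotent elements.

\begin{lemma} \label{nilpotent}
  We have $\ch(\Delta_\lambda) = (-1)^n q^{\sum_i \lambda_i(\lambda_i+1)/2}\, h_\lambda[X/(1-q)]$. In particular, these functions form a basis in degree $n$.
\end{lemma}
\begin{proof}
  By Lemma \ref{multiplicative}(i), we may assume $\lambda = (n)$. The coefficient of $\prod_i X_i^{\mu_i}$ on the left is
  \begin{equation*}
    1/\vol G_L = q^{\sum_{i<j} \mu_i\mu_j} \Big/ \prod_i \vol K_{\mu_i}.
  \end{equation*}
  Its coefficient in $h_n[X/(1-q)]$ is $\prod_i \prod_{j=1}^{\mu_i} (1-q^j)^{-1}$. The ratio of the two is $(-1)^n q^{n(n+1)/2}$.
\end{proof}

The next statement is a case of the homogeneity theorem of \cite{wald89}. We deduce it from Section \ref{sec:slope}, so that it is available for every $F$.
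\begin{lemma} \label{homogeneity}
  If $\gamma$ is regular semisimple and topologically nilpotent, then
  \begin{equation*}
    \ch(\Orb_\gamma) = \sum_\lambda \Gamma_\lambda(\gamma) \ch(\Delta_\lambda).
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $\theta$ be an invariant measure concentrated on the topologically nilpotent matrices. Its image $\theta'$ under $y \mapsto \pi(1+y)$ is concentrated on the isoclinic matrices of slope $1$. By definition, $\ch_1(\theta') = \ch(\theta)$ and $\ch(\theta') = \ch(\pi_*\theta)$. So Proposition \ref{prop:slope} gives
  \begin{equation*}
    \ch(\pi_*\theta) = q^{n(n-1)/2}\, \varphi_1(\ch(\theta)).
  \end{equation*}
  Taking $\theta = \Delta_\lambda$ shows that $\varphi_1$ is diagonal in the basis of Lemma \ref{nilpotent}, with nonzero eigenvalues. By \eqref{germs}, the two sides of the claim have the same image under a high power of $\varphi_1$. Hence they are equal.
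\end{proof}

\subsection{Proof of the main result}
\begin{thm} \label{mainthm}
  Let $F$ be any non-archimedean local field, and let $\gamma \in \Mat_n(F)$ be regular and integral.
  \begin{itemize}
   \item[i)] If $\gamma$ is elliptic with slope sequence $(e_0;\, s_1,e_1;\, \dots;\, s_N,e_N)$, then
    \begin{equation*}
      \ch(\Orb_\gamma) = \psi_{e_0}\, \varphi_{s_1} \psi_{e_1} \cdots \varphi_{s_N} \psi_{e_N} \Big( \frac{h_1}{1-q^{-1}} \Big).
    \end{equation*}
    In general, $\gamma$ is conjugate to a direct sum of elliptic elements $\gamma_j$, and $\ch(\Orb_\gamma) = \prod_j \ch(\Orb_{\gamma_j})$.
   \item[ii)] If $\gamma$ is regular semisimple and topologically nilpotent, then its germs are
    \begin{equation*}
      \Gamma_\lambda(\gamma) = (-1)^n\, q^{-\sum_i \lambda_i(\lambda_i+1)/2}\, \big\langle \ch(\Orb_\gamma)[(1-q)X],\ m_\lambda \big\rangle .
    \end{equation*}
   \item[iii)] Let $\gamma$ be elliptic, and let $\varpi$ be a uniformiser of $F[\gamma]$. The number of $\gamma$-stable chains of type $(r,0,\mu)$ modulo $\varpi^\Z$ is the value at $q$ of a polynomial with non-negative integer coefficients, which depends only on $\mu$ and the slope sequence. For $r=1$, where single lattices are counted, this polynomial is monic of the degree $\delta$ given by \eqref{totalindex}.
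   \item[iv)] Let $\gamma$ be elliptic and topologically nilpotent, with $n \geq 2$ and $d := v(\det\gamma)$. Choose a slope sequence whose first blow-up is along $\gamma$, so that $s_1 = d/n$. Then
    \begin{equation*}
      \sum_{\lambda} \frac{\Orb_\gamma(K_n \pi^\lambda K_n)}{\vol K_n}\, \widetilde H_\lambda = \varphi_{1/s_1} \psi_{e_1}\, \varphi_{s_2} \psi_{e_2} \cdots \varphi_{s_N} \psi_{e_N} \Big( \frac{h_1}{1-q^{-1}} \Big),
    \end{equation*}
    where $\lambda$ runs over the partitions of $d$ with at most $n$ parts, and $\pi^\lambda$ is the diagonal matrix with entries $\pi^{\lambda_i}$.
  \end{itemize}
\end{thm}
\begin{proof}
  i) Let $\gamma$ be elliptic, and identify $F^n$ with $V = F[\gamma]$. The $\gamma$-stable lattices are then the $R_0$-lattices, and the measure on $T = V^\times$ is the one defined by $R_0$. Unfolding the orbital integral gives
  \begin{equation*}
    N_{\Orb_\gamma}(r,0,\mu) = \sum_L 1/\vol(T \cap G_L),
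  \end{equation*}
  where $L$ runs over the $\gamma$-stable chains modulo $T$. Since lengths over $\cO$ are $e_0$ times lengths over $R_0$, this says
  \begin{equation*}
    \ch(\Orb_\gamma) = \ch(R_0,x_0)(X_0^{e_0}, X_1^{e_0}, \dots).
  \end{equation*}
  Now apply Corollary \ref{blowup} to each of the $N$ blow-ups, and \eqref{degree1} to $(R_N,x_N)$. Whenever the variables $X_j$ are raised to the power $e_i$, the cardinality of the residue field is raised to the same power. These two substitutions together are $\psi_{e_i}$. This proves the formula. The statement for general $\gamma$ follows from Lemmas \ref{descent} and \ref{multiplicative}(i).

  ii) Combine Lemmas \ref{nilpotent} and \ref{homogeneity}.

  iii) The chains in one $V^\times$-orbit form $[\cO_V^\times : T \cap G_L]$ classes modulo $\varpi^\Z$. Moreover $\vol \cO_V^\times = q^\delta (1-q^{-e_0 \cdots e_N})$. So by (i), the numbers in question are the coefficients of the monomials in
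  \begin{equation} \label{count}
    q^\delta\, \psi_{e_0}\, \varphi_{s_1} \psi_{e_1} \cdots \varphi_{s_N} \psi_{e_N}(h_1).
  \end{equation}
  In degree $m$, the operator $q^{\delta_s(m)} \varphi_s$ preserves symmetric functions with coefficients in $\Z[q]$, because $\delta_s(m) \geq \sum_i \delta_s(\lambda_i)$ for every partition $\lambda$ of $m$. The operators $\psi_e$ preserve them too. Together with \eqref{totalindex}, this shows that \eqref{count} has coefficients in $\Z[q]$. These polynomials have non-negative coefficients by Lemma \ref{positive}.

  For $r=1$ we evaluate \eqref{count} at $X = (1,0,0,\dots)$. This evaluation sends every $h_m$ to $1$, and it commutes with $\psi_e$. It sends $\varphi_s(h_m)$ to $1$ modulo $q^{-1}$, because only one $\alpha \in \Dyck_s(m)$ has $|\alpha| = \delta_s(m)$. Hence the leading term is $q^\delta$.

  iv) The maximal ideal of $R_0 = \cO[\gamma]$ is $(\gamma,\pi)$. So $(R_0,\gamma)$ is a planar pair, and $R_0/\gamma R_0 = \cO/\pi^d$. For a lattice $L = g\cO^n$, we have $g^{-1}\gamma g \in K_n \pi^\lambda K_n$ if and only if $\gamma L \subseteq L$ and $L/\gamma L \cong \bigoplus_i \cO/\pi^{\lambda_i}$. Unfolding as in (i), we see that the left hand side is $\ch(R_0,\gamma)$. Exchanging $x$ and $y$ in a blow-up replaces $s$ by $1/s$ and $z$ by $z^{-1}$, and we may keep the same $x'$. Hence $(R_1,x_1)$ is also a blow-up of $(R_0,\gamma)$, with slope $1/s_1$. Now apply Corollary \ref{blowup} as before.
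\end{proof}

Any elliptic element of $G_n$ and any double coset of $K_n$ can be multiplied by the same power of $\pi$ so that both become topologically nilpotent. Since the $\widetilde H_\lambda$ form a basis, part (iv) therefore determines all elliptic orbital integrals of all spherical Hecke functions.

\begin{example}
  Let $F = \Q_2$, and let $\gamma$ have characteristic polynomial $(t^2-8)^2 - 32t$. Then $v(\gamma) = 3/2$. The first blow-up has $x' = \gamma/2$ and $z = \gamma^2/8$, and the equation of $\gamma$ reads $(z-1)^2 = x'$. So $v(z-1) = 1/4$, and $F[\gamma]$ is a totally and wildly ramified field extension of degree $4$. The slope sequence is $(1;\, 3/2,1;\, 1/2,1)$. Since $\varphi_{1/2}(h_1) = h_2$, the number of $\gamma$-stable lattices modulo $\varpi^\Z$ is
  \begin{equation*}
    \sum_{\alpha \in \Dyck_{3/2}(2)} q^{|\alpha|} = 1 + q + 2q^2 + 3q^3 + 4q^4 + 4q^5 + 4q^6 + 3q^7 + q^8
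  \end{equation*}
  at $q=2$, which is $1123$. The coefficients are the even Betti numbers found by Piontkowski \cite{piontkowski} for the Jacobian factor of the complex plane branch with characteristic exponents $(4,6,7)$.
\end{example}

\end{document}
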